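\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{exmp}[thm]{Example}
\newtheorem*{cor}{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\eps}{\varepsilon}

\title{A counterexample to the determinant class conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
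We construct a finitely presented group and an injective square matrix over its integral group ring whose Fuglede--Kadison determinant is zero. It follows that the logarithmic estimate behind L\"uck's approximation theorem fails for a unimodular random rooted simplicial complex of bounded degree, and that there are $\ell^2$-acyclic closed manifolds whose $\ell^2$-torsion is not defined.
\end{abstract}

\maketitle

\section*{Introduction}
Schr\"odl-Baumann \cite{sb}, extending work of Elek \cite{elek}, attached to a unimodular random rooted simplicial complex $\mu$ of bounded degree the spectral measures $\nu_p^\mu$ of its Laplace operators and the $\ell^2$-Betti numbers $\nu^\mu_p(\{0\})$. He showed that these numbers are continuous under Benjamini--Schramm convergence of sofic complexes. As in L\"uck's approximation theorem \cite{lueck}, finite models are needed only to obtain the estimate
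\begin{equation}\label{eq-log}
\nu_p^\mu\big((0,\eps)\big)\le \frac{C}{\ln(1/\eps)}.
\end{equation}
Not every unimodular measure is sofic \cite{bclv,bcv}, so one would like to know whether (\ref{eq-log}) holds in general, at least with a constant depending on $\mu$.

For groups this is an old question. Let $A$ be a square matrix over the integral group ring $\Z G$, acting on $\ell^2(G)^n$, and let $\tau$ be the von Neumann trace, normalized by $\tau(1)=1$. The \emph{spectral density function} of $A$ is
\[F_A(\eps)=\tau\big(\mathbf 1_{[0,\eps]}(|A|)\big),\]
and $A$ is of \emph{determinant class} if $\int_{(0,1]}\ln\lambda\,dF_A(\lambda)>-\infty$. This condition implies the analogue of (\ref{eq-log}), and it is the condition under which $\ell^2$-torsion is defined \cite{bfkm}. The \emph{determinant class conjecture} states that it always holds, see \cite[Conjecture 3.94]{book}. We disprove it:

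\begin{thm*}
Let $\theta=1-10^{-6}$. There are a finitely presented group $G$ and a matrix $A\in M_n(\Z G)$, injective on $\ell^2(G)^n$, such that
\[F_A(\eps)\ge \frac1{(\ln(1/\eps))^{\theta}}\]
for all sufficiently small $\eps>0$. In particular $A$ is not of determinant class.
\end{thm*}

We deduce that (\ref{eq-log}) fails, for every $C$, on the universal cover of a finite $3$-dimensional simplicial complex. We also obtain $\ell^2$-acyclic closed manifolds of every dimension $d\ge6$ which are not of determinant class. The Theorem does not decide whether $\ell^2$-Betti numbers are continuous without soficity, since any uniform bound tending to zero could replace (\ref{eq-log}) for that purpose.

Determinant class was proved for residually amenable groups, among others, by Schick \cite{schick}, and for sofic groups by Elek and Szab\'o \cite{es}. They established the stronger determinant conjecture \cite[Conjecture 13.2]{book}, which asks that the logarithmic integral over $(0,\infty)$ be non-negative. That conjecture was recently disproved by OpenAI \cite{oai-det}. The matrix found there is invertible, so it has a spectral gap and is of determinant class. Kammeyer \cite{kammeyer} disproved the approximation of determinants by finite quotients, which is a different question. The largest spectral densities known to us are due to Grabowski \cite{grabowski}, who obtained the inequality of the Theorem for every exponent $\theta>1$. Determinant class fails as soon as the exponent reaches $1$.

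The idea is to build the number $1/q$ from group elements with far fewer than $\log q$ additions. In Section \ref{sec-prime} we find, for every large prime $p$, a short formula with dyadic coefficients which agrees with $1/p$ up to small rank. In Section \ref{sec-sum} we show that $k$ commuting short formulas can be added at a cost of about $k^{\theta_0}$, where $\theta_0<\theta$. Applied to $k$ different primes, this produces the reciprocal of their product. Section \ref{sec-main} packs these computations, for infinitely many $k$, into one matrix.

Several ingredients are borrowed. Combining polynomials of low degree on lines with a non-positively curved triangle complex is the method of \cite{oai-kap,oai-rf}, and lifting a factorization modulo $p$ in order to divide by $p$ is the method of \cite{oai-det}. We need a new version in which the number of terms does not grow with $p$. The saving in Lemma \ref{lem-network}, and the idea of extracting it from three shears and the intersection pattern of triples, come from OpenAI's work on the Fourier transform \cite{oai-fft}. Simulating formulas by commutators goes back to Ben-Or and Cleve \cite{bc}, and lamplighter groups are used to select a computation as in \cite{grabowski}. We prove all of these steps in the form in which we use them.

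\section{Signed groups and circuits}\label{sec-circuits}
All groups are countable, and $\log$ is the logarithm to base $2$.

\begin{defn}
A \emph{signed group} is a group $G$ with a distinguished central element $J$ of order two. We write $-g$ for $Jg$ and put $\Q_-G=\Q G/(1+J)$. An \emph{overgroup} of $G$ is a signed group which contains $G$ and has the same distinguished element.
\end{defn}

We identify $\Q_-G$ with $\frac{1-J}2\Q G$. It lies in the corner $\cN_-G=\frac{1-J}2\cN G$ of the group von Neumann algebra. The normalized trace of this corner is given by $\tau(\pm1)=\pm1$ and $\tau(g)=0$ for all other $g\in G$. For a square matrix $a$ over $\cN_-G$ we define $F_a$ as in the introduction, and we put $\rk a=1-F_a(0)$. We call $a$ \emph{injective} if $\rk a=1$. Equivalently, $a$ is invertible over the algebra $\cU$ of affiliated operators.

We use the following standard facts, see \cite[Chapters 1, 2 and 8]{book}. The function $F_a$ does not change on passing to an overgroup. The rank is subadditive, does not increase under multiplication, and is multiplicative for tensor products. Finally, $F_a(\eps)$ is the largest normalized dimension of a closed invariant subspace on which $\|av\|\le\eps\|v\|$.

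\begin{exmp}
\begin{enumerate}
\item For any group $K$, the group $K^\pm=K\times\langle J\rangle$ is signed and $\Q_-K^\pm=\Q K$. An amalgam of signed groups along subgroups containing $J$ is signed.
\item The central product $G\circ H=(G\times H)/\langle(J,J)\rangle$ of signed groups satisfies $\Q_-(G\circ H)=\Q_-G\otimes\Q_-H$.
\item Index the coordinates of $\Q^{2^r}$ by $x\in\F_2^r$. Let $X_i$ be the permutation matrix which flips $x_i$ and let $Z_i=\diag((-1)^{x_i})$. These matrices generate a finite signed group $\cP_r$ with $J=-1$. Up to sign its elements form an orthonormal basis of the matrix algebra. Hence there is a trace preserving identification
\[M_{2^r}(\Q_-G)=\Q_-(G\circ\cP_r).\]
We use it throughout to regard matrices of size $2^r$ as single elements.
\end{enumerate}
\end{exmp}

We need two measures of complexity.

\begin{defn}
Let $a\in\Q_-G$.
\begin{enumerate}
\item We say that $a$ has \emph{depth} at most $d$ if it is the value of a binary tree of sums and products of height at most $d$. The leaves are of the form $0$, $g$ or $g/2$, with $g$ in some overgroup of $G$.
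\item A \emph{circuit} is a finite directed acyclic graph with $m$ distinct input vertices and $m$ distinct output vertices. Its edges carry labels $g$ or $g/2$, with $g$ in some overgroup of $G$. It computes the $m\times m$ matrix whose $(i,j)$ entry is the sum, over all paths from input $j$ to output $i$, of the product of the labels, later edges being written on the left. We call it a \emph{$(c,m)$-circuit for $a$} if it computes $aI_m$ and has at most $cm$ vertices and edges in total.
\end{enumerate}
\end{defn}

Two overgroups of $G$ embed in their amalgam over $G$, so formulas and circuits can always be combined. For the same reason, a bound obtained for $a$ over a signed subgroup of $G$ is valid over $G$.

An element of depth $d$ has an $(O(2^d),m)$-circuit for every $m$. If $a$ has a $(c,m)$-circuit and $a'$ has a $(c',m)$-circuit, then $a+a'$ and $aa'$ have $(c+c'+O(1),m)$-circuits. Reversing all edges and taking adjoints of the labels gives a $(c,m)$-circuit for $a^*$.

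\begin{lem}\label{lem-monomial}
Let $r\ge2$.
\begin{enumerate}
\item A monomial matrix of size $2^r$ with non-zero entries in $G$ has depth $O(\log r)$.
\item A diagonal integer matrix of size $2^r$ with entries of absolute value at most $2^b$ has depth $O(\log(r+b))$. An integer of this size has depth $O(\log(2+b))$.
\end{enumerate}
\end{lem}
\begin{proof}
Consider first a diagonal matrix $\diag(g_x)$. Let $F$ be the free group on letters $h_x$, $x\in\F_2^r$, and put $H=G*_{\langle J\rangle}F^\pm$. The rules
\[\sigma\colon h_x\mapsto g_xh_x,\qquad t_y\colon h_x\mapsto h_{x+y}\quad(y\in\F_2^r)\]
define automorphisms of $H$ fixing $G$. We work over $H\rtimes(\Z*\F_2^r)$, where they become group elements. If $e_1,\dots,e_r$ is the standard basis of $\F_2^r$, then
\[T=\diag(t_x)=\prod_{i=1}^r\Big(\frac{1+Z_i}2+\frac{1-Z_i}2\,t_{e_i}\Big)\]
has depth $O(\log r)$. We have $T^2=1$ and $Th_0T=\diag(h_x)$. Therefore
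\[\diag(g_x)=\sigma\,Th_0T\,\sigma^{-1}\,Th_0^{-1}T\]
has depth $O(\log r)$.

By the theorem of Bene\v s \cite{benes}, every permutation of $\F_2^r$ is a product of $2r-1$ permutations of the form $x\mapsto x+f(x)e_i$, with $f$ independent of $x_i$. The matrix of such a factor is a diagonal matrix of size $2^{r-1}$ with entries $1$ and $X_i$ in $\cP_1$. So the first case applies to it, and a balanced product proves (1).

For (2), binary expansion writes the matrix as $\sum_{i\le b}2^i(D_i+D_i')/2$ with diagonal sign matrices $D_i,D_i'$, and $2^i=(1+1)^i$ has depth $O(\log(2+b))$.
\end{proof}

For dense matrices we use a theorem of Lotti and Romani \cite{lr}. Let $\omega(1,1,s)$ be the exponent of the bilinear complexity over $\Q$ of multiplying an $n\times n$ matrix by an $n\times n^s$ matrix. Then $\omega(1,1,s)-s\to1$ as $s\to\infty$.

\begin{lem}\label{lem-dense}
For every $\delta>0$ there is an integer $\beta\ge1$ with the following property. If $W$ is an integer matrix of size $2^r$, $r\ge2$, with entries of absolute value at most $2^r$, then $\beta^rW$ has depth at most $\delta r+O_\delta(\log r)$.
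\end{lem}
\begin{proof}
By the quoted theorem there are powers of two $n,n'\ge2$ and an integer $\rho\le n^\delta$ such that an $n\times n$ matrix can be multiplied by an $n\times n'$ matrix with $\rho nn'$ bilinear products. Divide the products into $\rho$ groups of equal size and clear denominators. For all $n\times n$ matrices $W$ this gives
\[\beta\,W\otimes I_{n'}=\sum_{i=1}^\rho P_iD_i(W)Q_i.\]
Here $P_i,Q_i$ are fixed integer matrices of size $nn'$, and $D_i(W)$ is diagonal with entries which are integer linear forms in $W$.

Let $t=\lceil r/\log n\rceil$. We take the $t$-th tensor power of this identity and extend it by linearity to all matrices of size $n^t$. Tensoring with an identity matrix only replaces $\cP_r$ by an overgroup. So for $W$ as in the statement, $\beta^tW$ is a sum of $\rho^t$ terms
\[(P_{i_1}\otimes\dots\otimes P_{i_t})\,D\,(Q_{i_1}\otimes\dots\otimes Q_{i_t}),\]
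where $D$ is a diagonal integer matrix whose size and entries are $2^{O_\delta(r)}$. By Lemma \ref{lem-monomial}, $D$ has depth $O_\delta(\log r)$. Each outer factor is a product of $t$ fixed integer matrices acting on single tensor factors, and these have bounded depth. Hence the sum has depth at most $t\log\rho+O_\delta(\log r)$. Multiplying by $\beta^{r-t}$ finishes the proof.
\end{proof}

\section{A short formula for $1/p$}\label{sec-prime}
Fix a prime $p>4^{100}$ and put $V=(\F_p^3)^{100}$. We give a point of $\F_p^3$ the colour $0$ if its first coordinate lies in $\{0,\dots,(p-1)/2\}$, and the colour $1$ otherwise. Taken in each factor, this defines a colouring $\chi\colon V\to\{0,1\}^{100}$. Let $S$ be the set of pairs of colours, so that $|S|=4^{100}$, and put
\[s(x,y)=(\chi(x),\chi(y))\in S\qquad(x,y\in V).\]
Choose distinct elements $\lambda_s\in\F_p$ for $s\in S$, and define
\[v_s=(1,\lambda_s,\lambda_s^2),\qquad V_s=(\F_pv_s)^{100}\subset V.\]
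By the Vandermonde determinant, any three of the subspaces $V_s$ are linearly independent.

\begin{lem}\label{lem-code}
There are integer $V\times V$ matrices $U_s,N_s$, $s\in S$, with entries in $[0,|V|^2]$ such that:
\begin{enumerate}
\item $U_s(x,x)=1$, and if $x'\ne x$ and $U_s(x,x')\ne0$, then $x'-x\in V_s$ and $\chi(x')\ne\chi(x)$;
\item $U_s\equiv N_s \pmod p$;
\item the rows of all the $N_s$ together span a subspace of $\Q^V$ of dimension at most $|V|/8$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\mathcal L$ be the space of polynomial functions $\F_p^3\to\F_p$ of degree less than $(p-1)/2$. Its dimension is $(p+3)(p+1)(p-1)/48\ge p^3/48$. For $z\in\F_p^3$, the line $z+\F_pv_s$ contains at least $(p-1)/2$ points of each colour. Lagrange interpolation therefore gives $u_{s,z}\in\mathcal L^\perp$ which is $1$ at $z$ and is otherwise supported on points of this line of the other colour.

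Let row $x=(x_1,\dots,x_{100})$ of $U_s$ be the lift of $u_{s,x_1}\otimes\dots\otimes u_{s,x_{100}}$ with entries in $[0,p)$. Then (1) holds. Modulo $p$, all rows lie in $(\mathcal L^\perp)^{\otimes100}$, whose dimension is at most $(47/48)^{100}|V|<|V|/8$. Expand the rows in a fixed basis of this space. Lifting both the basis vectors and the coefficients to $[0,p)$ defines the rows of $N_s$.
\end{proof}

\begin{lem}\label{lem-complex}
There is a finitely presented group $\Gamma$ with elements $g(x,y)$, $a_s(x,y)$, $b_s(x,y)$, for $x,y\in V$ and $s\in S$, such that:
\begin{enumerate}
\item $a_s(x,y)$ depends only on $x$ and $y+V_s$, and $b_s(x,y)$ depends only on $x+V_s$ and $y$;
\item $g(x,y)=a_s(x,y)b_s(x,y)$ if $s\ne s(x,y)$;
\item for $s=s(x,y)$, the element $t(x,y)=b_s(x,y)^{-1}a_s(x,y)^{-1}g(x,y)$ has infinite order.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\bar Y$ be the simplicial complex with vertices $L_x$, $R_y$ and $O_s(x,y)=(s,x+V_s,y+V_s)$ which is spanned by the triangles $\{L_x,O_s(x,y),R_y\}$. We make each triangle Euclidean and isosceles, with a right angle at $O_s(x,y)$ and legs of length one.

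We claim that every cycle in a vertex link has length at least $2\pi$. The link of $O_s(x,y)$ is a simple bipartite graph with edges of length $\pi/2$, so the claim holds there. The link of $L_x$ or $R_y$ is the incidence graph between the points of $V$ and the cosets of the $V_s$, with edges of length $\pi/4$. A cycle with four or six edges would give two or three non-zero vectors with sum zero, lying in different subspaces $V_s$. This is impossible, and the claim follows.

Remove the interiors of the triangles with $s=s(x,y)$ and call the result $Y$. Its links are subgraphs of those of $\bar Y$, so $Y$ is non-positively curved \cite[II.5.2 and II.5.6]{bh}. At a corner of angle $\alpha$ of a removed triangle, the two sides have distance at least $2\pi-\alpha>\pi$ in the link of $Y$. Thus the boundary of this triangle is a closed local geodesic. Local geodesics in the CAT(0) universal cover are geodesics \cite[II.1.4 and II.4.1]{bh}, so no non-zero power of this loop is null-homotopic.

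Put $\Gamma=\pi_1(Y)$. After the choice of a spanning tree, every oriented edge defines an element of $\Gamma$. Let $g(x,y)$, $a_s(x,y)$ and $b_s(x,y)$ be given by the edges $L_x\to R_y$, $L_x\to O_s(x,y)$ and $O_s(x,y)\to R_y$.
\end{proof}

\begin{prop}\label{prop-prime}
Let $\delta>0$. For every sufficiently large prime $p$ there are a signed group $G_p$ and an element $c_p\in\Q_-G_p$ of depth at most $\delta\log p$ such that
\[\rk(c_p-1/p)\le p^{-2}.\]
\end{prop}
\begin{proof}
We work with matrices over $\Z\Gamma$ whose rows and columns are indexed by $V\times V$. Let $\mathsf g,\mathsf a_s,\mathsf b_s,\mathsf t$ be the diagonal matrices given by Lemma \ref{lem-complex}, and let $\Pi_s$ be the coordinate projection onto $\{s(x,y)=s\}$. For a $V\times V$ matrix $B$ write $B'=B\otimes1$ and $B''=1\otimes B$. The two lemmas show that $U_s'$ commutes with $\mathsf b_s$, that $U_s''$ commutes with $\mathsf a_s$, and that
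\[\Pi_sU_s'U_s''\Pi_s=\Pi_s,\qquad \mathsf b_s-\mathsf a_s^{-1}\mathsf g=\Pi_s\mathsf b_s(1-\mathsf t).\]
Multiplying the second equation on the left by $\Pi_sU_s'U_s''$ gives
\[\Pi_s\big(U_s''\mathsf b_sU_s'-U_s'\mathsf a_s^{-1}U_s''\mathsf g\big)=\Pi_s\mathsf b_s(1-\mathsf t).\]
For a family $B=(B_s)$ put
\[\Phi(B)=\sum_{s\in S}\mathsf b_s^{-1}\Pi_s\big(U_s''\mathsf b_sB_s'-U_s'\mathsf a_s^{-1}B_s''\mathsf g\big).\]
Since $\sum_s\Pi_s=1$, we have shown that $\Phi(U)=1-\mathsf t$. With the integer matrices $W_s=(U_s-N_s)/p$ this reads
\begin{equation}\label{eq-divide}
1-\mathsf t=\Phi(N)+p\,\Phi(W).
\end{equation}

Choose $r$ with $\kappa:=|V|^2/2^r\in(1/2,1]$. We enlarge all matrices to size $2^r$, extending the diagonal matrices of group elements by $1$ and the integer matrices by $0$. Equation (\ref{eq-divide}) remains true. By Lemma \ref{lem-code}(3), all the $N_s'$ have a common right factor with at most $|V|^2/8$ rows, and so do all the $N_s''$. Hence $\rk\Phi(N)\le\kappa/4$.

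For each of the elements $t=t(x,y)$, we amalgamate $\Gamma^\pm$ along $\langle J,t\rangle$ with the group $\langle J,z\rangle\rtimes\langle t\rangle$. Here $\langle J,z\rangle\cong\F_2^2$ and $tzt^{-1}=-z$. The projection $e(x,y)=(1+z)/2$ has trace $1/2$ and satisfies $e(x,y)\,t\,e(x,y)=0$. Let $\mathsf e=\diag(e(x,y))$, extended by $0$. Then $\tau(\mathsf e)=\kappa/2$ and $\mathsf e(1-\mathsf t)\mathsf e=\mathsf e$. For $c=\mathsf e\Phi(W)\mathsf e$, Equation (\ref{eq-divide}) gives
\[1-pc=(1-\mathsf e)+\mathsf e\Phi(N)\mathsf e,\qquad\text{so}\qquad \rk(1-pc)\le1-\frac\kappa2+\frac\kappa4\le\frac78.\]

The element $c$ is a sum of a bounded number of products of bounded length. Each product contains exactly two dense integer matrices, and its other factors have depth $O(\log r)$ by Lemma \ref{lem-monomial}. Let $\beta$ be given by Lemma \ref{lem-dense} for $\delta/700$. Then $\beta^{2r}c$ has depth at most $\delta r/700+O_\delta(\log r)$. If $p>\beta$, there are integers $u,u'$ of absolute value $2^{O_\delta(r)}$ with $u\beta^{2r}+u'p=1$. The element $\tilde c=u\beta^{2r}c+u'$ satisfies the same depth estimate. Moreover $1-p\tilde c=u\beta^{2r}(1-pc)$ has rank at most $7/8$.

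Finally, take $n=\lceil20\ln p\rceil$ copies $\tilde c_1,\dots,\tilde c_n$ of $\tilde c$ in the factors of a central product, and put
\[c_p=\sum_{i=1}^n\tilde c_i\prod_{j<i}(1-p\tilde c_j).\]
Then $1-pc_p=\prod_i(1-p\tilde c_i)$ has rank at most $(7/8)^n\le p^{-2}$. Since $r\le1+600\log p$, the depth of $c_p$ is at most $\frac67\delta\log p+O_\delta(\log\log p)$.
\end{proof}

\section{Sums of commuting elements}\label{sec-sum}
From now on $k=37^i$ is a power of $37$. We put
\[w=129272,\qquad m_k=w^i,\qquad\theta_0=\log_{37}\Big(37-\frac{26}w\Big)<1-1.5\cdot10^{-6}.\]
Note that $m_k\le k^4$.

\begin{lem}\label{lem-network}
Let $y_1,\dots,y_k,z_1,\dots,z_k$ be a basis of a multiplicatively written group $K\cong\F_2^{2k}$. Then
\[\Omega_k=\prod_{j=1}^k\frac{1+y_j+z_j-y_jz_j}2\in\Q_-K^\pm\]
has an $(O(k^{\theta_0}),m_k)$-circuit.
\end{lem}
\begin{proof}
We construct the circuits recursively, starting from any circuit for $\Omega_1$. Let $k\ge37$. Evaluation at the characters $y_j\mapsto(-1)^{\alpha_j}$, $z_j\mapsto(-1)^{\gamma_j}$ identifies $\Q K$ with the algebra of functions of $(\alpha,\gamma)$. Under it $\Omega_k$ becomes $(-1)^{\sum\alpha_j\gamma_j}$. Arrange $\alpha$ and $\gamma$ as matrices with $37$ rows, and define
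\[\Omega(P)=(-1)^{\operatorname{tr}(\alpha^{T}P\gamma)}\qquad(P\in M_{37}(\F_2)).\]
Then $\Omega(P+P')=\Omega(P)\Omega(P')$ and $\Omega(I_{37})=\Omega_k$. For $Q,Q'\in GL_{37}(\F_2)$, a linear change of variables gives an automorphism of $K$ which sends every $\Omega(P)$ to $\Omega(QPQ')$.

We work over $(K\rtimes\Aut K)^\pm$. If $P$ has rank one, then $\Omega(P)$ is conjugate to $\Omega_{k/37}$ by a group element. We temporarily allow such elements as edge labels and refer to these edges as \emph{calls}. In general, multiplication by $\Omega(P)$ takes $\operatorname{rank}P$ calls.\smallskip

\noindent\textbf{Claim:} The matrix $\Omega_kI_w$ is computed by a circuit with $37w-26$ calls whose size does not depend on $k$.\smallskip

Fix $13$ of the $37$ coordinates and let $I$ be the projection onto them. Let $x,y$ range over the $286$ three-element subsets of these coordinates, with indicator vectors $u_x$ over $\F_2$. Put
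\[E_x=u_xu_x^T,\qquad L_{xy}=\frac{|x\cap y|-1}2\in\Q.\]
Each $E_x$ is an idempotent of rank one, and $L_{xx}=1$. The matrix $L$ factors as $L'L''$ with inner dimension $14$ and entries in $\{0,1,\pm\frac12\}$: there is one index for each coordinate and one for the constant term.

Let $\cE$ be the set of ordered pairs $x\ne y$ with $L_{xy}\ne0$. These are the pairs with $|x\cap y|\in\{0,2\}$, so $|\cE|=286\cdot(120+30)=42900$. For $(x,y)\in\cE$ we have $E_xE_y=E_yE_x=0$. Hence $I-E_x$ has rank $12$ and $I-E_x-E_y$ has rank $11$.

From inputs $\xi_x$, $\eta_x$ and $\zeta_{xy}$, where $(x,y)\in\cE$, we compute in turn
\begin{align*}
\xi_x'&=\Omega(I-E_x)\,\xi_x,\\
\rho&=L'\,\Omega(I)\,L''\xi',\\
\psi_{xy}&=\Omega(I-E_x-E_y)\big(\Omega(E_y)\zeta_{xy}+\xi_y\big),\\
\zeta_{xy}'&=\Omega(E_x)\psi_{xy}-\xi_y',\\
\eta_x'&=\Omega(I-E_x)\Big(\eta_x+\rho_x+\sum_{y:(x,y)\in\cE}L_{xy}\zeta_{xy}\Big)-\sum_{y:(x,y)\in\cE}L_{xy}\psi_{xy}.
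\end{align*}
This takes $12$ calls for each $\xi_x'$ and each $\eta_x'$, then $13$ calls for each pair in $\cE$, and $14\cdot13$ calls for $\rho$. We have
\[\rho_x=\sum_yL_{xy}\Omega(E_y)\xi_y,\qquad\psi_{xy}=\Omega(I-E_x)\big(\zeta_{xy}+\Omega(E_y)\xi_y\big).\]
Consequently
\[\zeta_{xy}'=\Omega(I)\zeta_{xy},\qquad\eta_x'=\Omega(I-E_x)\big(\eta_x+\Omega(E_x)\xi_x\big).\]

Let $E$ be the projection onto one of the $13$ coordinates and put $\omega=\Omega(E)$. Every $E_x$ is conjugate to $E$ in $GL_{13}(\F_2)$. We conjugate the pair $(\xi_x,\eta_x)$ by the corresponding group element, which needs no calls. We also multiply each $\zeta'_{xy}$ by $\Omega(I_{37}-I)$, which needs $24$ calls. The resulting circuit multiplies each $\zeta_{xy}$ by $\Omega_k$, and acts on each pair $(\xi_x,\eta_x)$ by
\[\Omega(I-E)\begin{pmatrix}1&0\\ \omega&1\end{pmatrix}.\]

Since $37=1+3\cdot12$, the coordinates are covered by three sets of size $13$ which share only the coordinate of $E$. We apply the three corresponding circuits one after the other, to the same pairs $(\xi_x,\eta_x)$ but to three different sets of inputs $\zeta_{xy}$. In the second circuit we conjugate each pair by $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. As $\omega^2=1$, each pair is transformed by
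\[\Omega(I_{37}-E)\begin{pmatrix}1&0\\ \omega&1\end{pmatrix}\begin{pmatrix}1&-\omega\\0&1\end{pmatrix}\begin{pmatrix}1&0\\ \omega&1\end{pmatrix}=\Omega_k\begin{pmatrix}0&-1\\1&0\end{pmatrix}.\]
After a signed permutation, all $572+3\cdot42900=w$ inputs have been multiplied by $\Omega_k$. The number of calls is
\[36\cdot572+37\cdot3\cdot42900+3\cdot14\cdot13=37w-26,\]
which proves the claim.\smallskip

Suppose that $\Omega_{k/37}$ has a $(c,m)$-circuit. Take $m$ disjoint copies of the circuit of the claim. For each call, replace its $m$ copies by one conjugate of the circuit for $\Omega_{k/37}I_m$. This gives a $\big((37-26/w)c+O(1),\,wm\big)$-circuit for $\Omega_k$, and the lemma follows.
\end{proof}

\begin{lem}\label{lem-involutions}
Let $k\ge37$ and let $z_1,\dots,z_k$ be a basis of a multiplicatively written group $K\cong\F_2^k$. Over an overgroup of $K^\pm$ there is an element $\Sigma$ with an $(O(k^{\theta_0}),m_k)$-circuit such that
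\[\rk\big(\Sigma-(z_1+\dots+z_k)\big)\le1/k.\]
\end{lem}
\begin{proof}
Put $r=\lceil3\log k\rceil$ and $N=2^r-1$. Let $B\cong(\Z/N)^{k+1}$ have the basis $t_0,\dots,t_k$, written multiplicatively. For $1\le j\le k$ let $y_j\in\Aut B$ invert $t_j$ and fix the other basis elements. Let $\sigma\in\Aut B$ fix $t_0$ and send $t_j$ to $t_jt_0$ for $j\ge1$. We identify $t_0$ with a generator of $\F_{2^r}^\times$ and form
\[H=(B\rtimes\Aut B)*_{\langle t_0\rangle}(\F_{2^r}\rtimes\F_{2^r}^\times).\]
The $z_j$ are central in $K\times H$. So we may compute on their joint eigenspaces and treat them as signs. Put $s=z_1+\dots+z_k\in[-k,k]$.

The element $\Omega_k$ formed from the $y_j$ and $z_j$ is the product of those $y_j$ for which $z_j=-1$. With $v=t_1\cdots t_k$ we get $\Omega_kv\Omega_k=\prod_jt_j^{z_j}$, and therefore
\[\sigma\,\Omega_kv\Omega_k\,\sigma^{-1}\,\Omega_kv^{-1}\Omega_k=t_0^{\,s}.\]
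By Lemma \ref{lem-network}, both $t_0^{\,s}$ and its adjoint $t_0^{-s}$ have $(O(k^{\theta_0}),m_k)$-circuits.

The group algebra of the additive group $\F_{2^r}$ has $2^r$ minimal projections, each of trace $2^{-r}$. Those belonging to non-trivial characters can be numbered $P_0,\dots,P_{N-1}$ so that $t_0P_lt_0^{-1}=P_{l+1}$, with indices modulo $N$. Put $D=\sum_llP_l$. Identifying $\F_{2^r}$ with $\langle Z_1,\dots,Z_r\rangle\subset\cP_r$, we see from Lemma \ref{lem-monomial} that $D$ has depth $O(\log r)$. Hence
\[\Sigma=t_0^{-s}Dt_0^{\,s}-D\]
has a circuit of the required size. For $k\le l<N-k$ we have $\Sigma P_l=sP_l$. Thus $\rk(\Sigma-s)\le(2k+1)2^{-r}\le1/k$.
\end{proof}

\begin{prop}\label{prop-sum}
There is an absolute constant $C$ with the following property. Let $k\ge37$, let $a_j\in\Q_-G_j$ have depth at most $d$ for $j=1,\dots,k$, and put $\Lambda=5^d(\log k)^C$. Then over an overgroup of $G_1\circ\dots\circ G_k$ there is an element $\Sigma$ with a $(\Lambda k^{\theta_0},m_k)$-circuit such that
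\[\rk\big(\Sigma-(a_1+\dots+a_k)\big)\le\Lambda/k.\]
\end{prop}
\begin{proof}
We enlarge $G_j$ so that it contains the group elements occurring in the formula for $a_j$. We may also assume that each such $g$ is a product of two elements of square $1$. To achieve this, amalgamate along $\langle J,g\rangle$ with the extension of this abelian group by its inversion automorphism.

For a family $b=(b_j)$ with $b_j\in\Q_-(G_j\circ\cP_2)$, let $\mathcal S(b)=\sum_jb_j$, taken in the central product of the groups $G_j\circ\cP_2$. Different factors commute, so for additive commutators we have
\begin{equation}\label{eq-lie}
[\mathcal S(b),\mathcal S(b')]=\mathcal S([b,b']).
\end{equation}
We call $\mathcal S(b)$ \emph{basic} if $b_j=s_j\pi$, where $s_j\in G_j$ has square $1$ and $\pi\in\cP_2$ is a non-central involution. In this case the $b_j$ and $J$ generate a copy of $(\F_2^k)^\pm$, so Lemma \ref{lem-involutions} applies. By an \emph{expression} we mean a binary tree of sums and products whose leaves are basic sums or the constants $\pm1,\frac12$. Let $e_{uv}$ be the matrix units of $\Q_-\cP_2=M_4(\Q)$.\smallskip

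\noindent\textbf{Claim:} For $u\ne v$, the sum $\mathcal S(ae_{uv})$ has an expression with $O(5^d)$ leaves.\smallskip

Let $X\in\{X_1,X_2,X_1X_2\}$ be the permutation matrix which exchanges $u$ and $v$. If $s=(s_j)$ consists of elements of square $1$, then
\[2se_{uv}=[sX,e_{vv}]+[e_{uu},[sX,e_{vv}]].\]
Inside these commutators we may subtract $\frac14$ from $e_{uu}$ and $e_{vv}$. What remains is a combination of $Z_1,Z_2,Z_1Z_2$ with coefficients $\pm\frac14$. By (\ref{eq-lie}), $\mathcal S(se_{uv})$ has an expression of bounded size.

For an index $l\notin\{u,v\}$ and arbitrary families $a',a'',a'''$ we have
\begin{equation}\label{eq-step}
\mathcal S\big((a'a''+a''')e_{uv}\big)=\big[\mathcal S(a'e_{ul}),\mathcal S(a''e_{lv})\big]+\mathcal S(a'''e_{uv}).
\end{equation}
This covers the families of group elements which occur in the formulas. Each of $0$, $g/2$ and $g$ is a quarter of a sum of four elements $\pm g$, so the claim holds for $d=0$. If $d>0$, every $a_j$ can be written as $a_j'a_j''+a_j'''$, where each of the three terms is $0$, $1$ or the value of a proper subformula. Written out, the right side of (\ref{eq-step}) contains five sums $\mathcal S(\cdot)$. The claim follows by induction.\smallskip

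Adding four such expressions gives one for $\mathcal S(aX_1)$. It remains to remove the factor $X_1$. We attach $n=\lceil2\log k\rceil$ copies of $\cP_2$ to each $G_j$ and denote the element $X_1$ of the $l$-th copy by $X^{(l)}$. In the $j$-th factor,
\[a_j+\sum_{l=1}^n\Big(a_j\prod_{l'<l}(1+X^{(l')})\Big)X^{(l)}=a_j\prod_{l=1}^n(1+X^{(l)}).\]
The right side has rank at most $2^{-n}\le k^{-2}$. The coefficient of $X^{(l)}$ has a formula of height $d+O(\log n)$ which involves only $G_j$ and the first $l-1$ copies of $\cP_2$. Its new leaves have square $1$, so the claim applies to it with the $l$-th copy of $\cP_2$.

Summing over $j$, we find that $a_1+\dots+a_k$ agrees, up to rank $1/k$, with an expression with at most $5^d(\log k)^{O(1)}$ leaves. We now replace each basic sum by the element given by Lemma \ref{lem-involutions}. Each replacement of a leaf changes the value by rank at most $1/k$, and the resulting element has a circuit of the asserted size.
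\end{proof}

\section{Spectral density and proof of the Theorem}\label{sec-main}
We recall the statement.

\begin{thm*}
Let $\theta=1-10^{-6}$. There are a finitely presented group $G$ and an injective matrix $A\in M_n(\Z G)$ with $F_A(\eps)\ge(\ln(1/\eps))^{-\theta}$ for all sufficiently small $\eps>0$. In particular $A$ is not of determinant class.
\end{thm*}

We fix $\delta=10^{-8}$, so that $\theta_0+11\delta<\theta$. The proof needs four lemmas. The first one combines the two preceding sections.

\begin{lem}\label{lem-tiny}
For every sufficiently large power $k$ of $37$ there is an injective element $a$, over some signed group, which has a $(k^{\theta_0+9\delta},m_k)$-circuit and satisfies $F_a(4^{-k})\ge1/4$.
\end{lem}
\begin{proof}
By Chebyshev's estimate there are distinct primes $p_1,\dots,p_k$ in $[k,k^2]$. Let $q\ge2^k$ be their product. The Chinese remainder theorem gives integers $0\le u_j<p_j$ and $0\le u_0\le k$ with
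\[\frac1q=\sum_{j=1}^k\frac{u_j}{p_j}-u_0.\]
Let $c_{p_j}$ be given by Proposition \ref{prop-prime}. For large $k$ the elements $u_jc_{p_j}$ have depth at most $3\delta\log k$, so Proposition \ref{prop-sum} applies to them with $\Lambda\le k^{8\delta}$. Put $b=\Sigma-u_0$, and let $H$ be a signed group over which $b$ is defined. Then $b$ has an $(O(k^{\theta_0+8\delta}),m_k)$-circuit, and
\[\rk(b-1/q)\le k^{8\delta-1}+k\cdot k^{-2}\le1/4.\]
In particular $\ker b$ has dimension at most $1/4$.

We pass to $H*_{\langle J\rangle}(\Z/2)^\pm$ and put $e=(1+z)/2$, where $z$ generates $\Z/2$. By the normal form in amalgams, $e$ is freely independent of $\cN_-H$. Two free projections whose traces have sum at most $1$ have ranges with trivial intersection \cite[Example 3.6.7]{vdn}. Hence $\ker b\cap\ker e=0$, so $a=b^*b+e$ is injective.

The subspace $\ker(b-1/q)\cap\ker e$ has dimension at least $1/4$, and on it $\|a^{1/2}v\|=\|v\|/q$. Therefore $F_a(q^{-2})=F_{a^{1/2}}(1/q)\ge1/4$. The circuit bound for $a$ follows from that for $b$.
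\end{proof}

\begin{lem}\label{lem-schur}
Let $M=\left(\begin{smallmatrix}P&-Q\\R&0\end{smallmatrix}\right)$ be a matrix of size $N$ over $\Q_-G$, where $P$ is injective of size $N-m$. Suppose that $a=RP^{-1}Q\in M_m(\cU)$ is bounded and injective. Then $M$ is injective and $F_M\ge\frac mNF_a$.
\end{lem}
\begin{proof}
Both $P$ and its Schur complement $a$ are invertible over $\cU$, hence so is $M$. Let $\mathcal H$ be the range of $\mathbf 1_{[0,\eps]}(|a|)$, and consider the space of pairs $(v',v)$ with $v\in\mathcal H$ and $Pv'=Qv$. It is the kernel of a map from a space of unnormalized dimension $N-m+mF_a(\eps)$ to one of dimension $N-m$. So its unnormalized dimension is at least $mF_a(\eps)$. On this space $M(v',v)=(0,av)$, which has norm at most $\eps\|(v',v)\|$.
\end{proof}

\begin{lem}\label{lem-compress}
There is an absolute constant $C$ with the following property. Let $a$ be injective and have a $(c,m)$-circuit, where $cm\ge4$. Then there is an injective element $a'$, over some signed group, which has a $((\log cm)^C,1)$-circuit and satisfies $F_{a'}\ge F_a/(Cc)$.
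\end{lem}
\begin{proof}
Replace every vertex of the circuit by a directed path with labels $1$, and attach first the incoming and then the outgoing edges at different vertices of this path. Inputs are placed at the start of the path and outputs at its end. All degrees are now bounded and the size is $O(cm)$.

Let $B$ be the nilpotent matrix of edge labels, and let $Q$ and $R$ be the matrices which mark the inputs and the outputs. Then $R(1-B)^{-1}Q=aI_m$. After adding isolated vertices,
\[M=\begin{pmatrix}1-B&-Q\\R&0\end{pmatrix}\]
has size $2^r=O(cm)$. By Lemma \ref{lem-schur}, $M$ is injective and $F_M\ge F_a/O(c)$.

Every row and column of $M$ contains a bounded number of terms $g$ or $g/2$. By K\H{o}nig's edge colouring theorem, $M$ is a sum of a bounded number of matrices with at most one term in each row and column. Each of these is a quarter of a sum of four monomial matrices of group elements. By Lemma \ref{lem-monomial}, the matrix $M$, regarded as a single element $a'$, has depth $O(\log r)$. So it has an $(r^{O(1)},1)$-circuit.
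\end{proof}

\begin{lem}\label{lem-bounded}
There is an integer $n_0$ with the following property. For every sufficiently large power $k$ of $37$ there are a signed group $H_k$ and elements $g_{k,1},\dots,g_{k,n_0}\in H_k$ whose sum $b_k\in\Q_-H_k$ is injective and satisfies
\[F_{b_k}(2^{-k})\ge k^{-\theta_0-10\delta}.\]
\end{lem}
\begin{proof}
Let $C$ be as in Lemma \ref{lem-compress}. Choose an integer $c_0\ge\max(C,4)$ such that $(\log c)^C\le\sqrt c$ for all $c\ge c_0$. We apply Lemma \ref{lem-compress} to the element of Lemma \ref{lem-tiny}. This loses a factor $Ck^{\theta_0+9\delta}$ in the spectral density and gives an element with a $(c_1,1)$-circuit, where $c_1=(\log k)^{O(1)}$.

As long as $c_l>c_0$ we apply the lemma again, with $c_{l+1}=\sqrt{c_l}$. These steps lose a factor of at most $\prod_lc_l^2\le c_1^4$ in total. For large $k$ we end with an injective element $a$ which has a $(c_0,1)$-circuit and satisfies $F_a(4^{-k})\ge k^{-\theta_0-10\delta}$.

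This circuit has at most $2^{c_0}$ paths, each of length at most $c_0$. Thus $b_k=2^{c_0+1}a$ is a sum of an even number of group elements, and this number is at most $n_0=2^{2c_0+1}$. We fill up the sum with pairs $1,-1$. Finally, $2^{c_0+1}4^{-k}\le2^{-k}$ for large $k$.
\end{proof}

We can now put all the $b_k$ into one matrix.

\begin{proof}[Proof of the Theorem]
Let $k_1$ be a power of $37$ which is large enough for Lemma \ref{lem-bounded} and satisfies $k_1^\delta\ge2$. Put $k_n=k_1^n$ for $n\ge1$. Let $F$ be the free group on letters $h_n$, $n\in\Z$, and let $H'$ be the amalgam of $F^\pm$ and all the $H_{k_n}$ along $\langle J\rangle$. We define automorphisms of $H'$ which fix every $H_{k_n}$ by
\[x\colon h_n\mapsto h_{n+1},\qquad\sigma_j\colon h_n\mapsto\begin{cases}g_{k_n,j}h_n&n\ge1,\\h_n&n\le0,\end{cases}\qquad(1\le j\le n_0).\]
Let $H$ be the semidirect product of $H'$ with the free group on $x,\sigma_1,\dots,\sigma_{n_0}$, and consider the signed group $G_0=H\times(\Z/2\wr\Z)$.

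Let $t$ be the shift of the lamplighter group and let $z$ be the lamp at $0$. The projections $e_n=t^n\frac{1+z}2t^{-n}$ commute and are independent, each of trace $1/2$. For $n\ge1$ put
\[P_n=e_0(1-e_1)\cdots(1-e_{n-1})e_n.\]
These projections are pairwise orthogonal, with $\tau(P_n)=2^{-n-1}$ and $\sum_nP_n=e_0$. The projections $t^{-n}P_nt^n$ are pairwise orthogonal as well.

The element $v=(1-e_0)tx$ satisfies $\rk v^n=2^{-n}$. So $1-v$ is injective, and its inverse in $\cU$ is $\sum_{n\ge0}v^n$, the series converging in rank. Hence
\[T:=e_0\,tx\,(1-v)^{-1}e_0=\sum_{n\ge1}P_nt^nx^n,\qquad Y:=Th_0T^*=\sum_{n\ge1}P_nh_n.\]
It follows that
\[b:=1-e_0+\sum_{j=1}^{n_0}\sigma_jY\sigma_j^{-1}Y^*=1-e_0+\sum_{n\ge1}P_nb_{k_n}.\]
This operator is bounded and injective, and
\begin{equation}\label{eq-final}
F_b(2^{-k_n})\ge2^{-n-1}k_n^{-\theta_0-10\delta}\ge\tfrac12\,k_n^{-\theta_0-11\delta}.
\end{equation}

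Consider the elements $RP^{-1}Q\in\cU$, where $R$ is a row, $Q$ is a column and $P$ is an injective square matrix over $\Q_-G_0$. They include $\Q_-G_0$ and $(1-v)^{-1}$. They are closed under adjoints, and under sums by means of block diagonal matrices. They are also closed under products, because
\[R_1P_1^{-1}Q_1\,R_2P_2^{-1}Q_2=\begin{pmatrix}R_1&0\end{pmatrix}\begin{pmatrix}P_1&-Q_1R_2\\0&P_2\end{pmatrix}^{-1}\begin{pmatrix}0\\Q_2\end{pmatrix}.\]
So $b$ has this form. Lemma \ref{lem-schur} gives an injective matrix $M$ over $\Q_-G_0$, of some size $N$, with $F_M\ge F_b/N$.

We regard $M$ as a matrix over $\frac{1-J}2\Q G_0$ and choose an integer $D\ge1$ such that $A=D\big(M+\frac{1+J}2I_N\big)$ has entries in $\Z G_0$. Then $A$ is injective on $\ell^2(G_0)^N$, and $F_A(D\eps)\ge F_b(\eps)/(2N)$. For small $\eps$, let $n$ be minimal with $D2^{-k_n}\le\eps$. Then $k_n=O(\ln(1/\eps))$, so (\ref{eq-final}) gives a constant $c>0$ with
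\[F_A(\eps)\ge c\,(\ln(1/\eps))^{-\theta_0-11\delta}.\]
For sufficiently small $\eps$ the right side is at least $(\ln(1/\eps))^{-\theta}$. In particular
\[\int_{(0,1]}\ln(1/\lambda)\,dF_A(\lambda)=\int_0^1\frac{F_A(\eps)}\eps\,d\eps=\infty.\]

It remains to make the group finitely presented. Each $H_k$ was built from finite groups, finitely generated free groups and fundamental groups of explicit finite complexes. We used finitely many direct, central and semidirect products, and amalgams along finitely generated subgroups. Once the constants and the bilinear identity in Lemma \ref{lem-dense} are fixed, all other choices can be made by finite search. Thus a finite presentation of $H_k$ and words for the $g_{k,j}$ can be computed from $k$. So $G_0$ has a recursively enumerable presentation on countably many generators. By Higman's embedding theorem \cite{higman}, it is a subgroup of a finitely presented group $G$. Passing from $G_0$ to $G$ does not change $F_A$.
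\end{proof}

The universal cover of a finite connected simplicial complex, rooted at a lift of a uniformly chosen vertex, is a unimodular random rooted simplicial complex $\mu$ of bounded degree. Its measure $\nu_p^\mu$ is the von Neumann spectral measure of the $p$-th Laplace operator, divided by the number of vertices of the finite complex \cite{sb}.

\begin{cor}
\begin{enumerate}
\item There is a finite connected $3$-dimensional simplicial complex whose universal cover $\mu$ has vanishing $\ell^2$-Betti numbers and satisfies
\[\nu_3^\mu\big((0,\eps)\big)\ge c\,(\ln(1/\eps))^{-\theta}\]
for some $c>0$ and all small $\eps>0$. In particular (\ref{eq-log}) fails for every $C$.
\item In every dimension $d\ge6$ there is a closed smooth manifold whose universal cover is $\ell^2$-acyclic and not of determinant class.
\end{enumerate}
\end{cor}
\begin{proof}
We use the theorem of Gromov and Shubin \cite{gs}, see \cite[Theorem 2.55]{book}. For a finite complex, the trace of $\mathbf 1_{(0,\eps]}(|\partial_p|)$ on the universal cover is a homotopy invariant, up to rescaling small $\eps$ by a constant factor.

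(1) Let $G$ and $A\in M_n(\Z G)$ be as in the Theorem, and let $X_0$ be a finite presentation complex of $G$. The universal cover of $X_0\times S^1$ is $\ell^2$-acyclic. We wedge $n$ two-spheres to $X_0\times S^1$ and attach $n$ three-cells to them according to $A$. The cellular chain complex of the universal cover acquires a direct summand in degrees $3$ and $2$ with differential $A$. It is therefore still $\ell^2$-acyclic, and $\partial_3$ satisfies the estimate of the Theorem up to a constant factor. Let $X$ be a homotopy equivalent finite $3$-dimensional simplicial complex. Since $\Delta_3=\partial_3^*\partial_3$, it has the required properties.

(2) Embed $X$ in $\R^{d+1}$ and let $N$ be a smooth regular neighbourhood. It has a handle decomposition with handles of index at most $3$. Dually, $N\simeq X$ is obtained from $\partial N$, up to homotopy, by attaching cells of dimension at least $d-2\ge4$. These cells change neither the fundamental group nor $\partial_3$. Hence the universal cover of $\partial N$ is not of determinant class. By Poincar\'e--Lefschetz duality the pair $(N,\partial N)$ is $\ell^2$-acyclic, because $N$ is. The long exact sequence shows that the same holds for $\partial N$.
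\end{proof}

\end{document}
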